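# Padé approximants on arbitrary S-contours: a Szegő theorem, and a bound on spurious poles for all algebraic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baratchart and Yattselev proved strong asymptotics of Padé approximants to Cauchy integrals of Dini-continuous, zero-free densities on a three-arc Chebotarëv continuum. We extend their theorem to every algebraic S-contour and to complex measures of Szegő class, which may vanish, be discontinuous and have a singular part. We also bound the number of spurious poles for every algebraic function, with no general position assumption. This proves conjectures of Stahl and of Gonchar and the Chudnovskys.

## 1. Background and results

Let $f$ be holomorphic at $\infty$. Choose polynomials $p_n$ and $q_n\not\equiv0$ of degree at most $n$ with
$$R_n:=q_nf-p_n=O(z^{-n-1}).$$
The diagonal Padé approximant is $\pi_n=p_n/q_n$.

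An (algebraic) *S-contour* is a finite union $\Delta$ of analytic arcs, meeting only at endpoints, with two properties. The complement $D=\overline{\mathbb C}\setminus\Delta$ is connected, and its Green function $g$ with pole at $\infty$ has equal normal derivatives on the two sides of each arc. The *valence* $k$ of a point of $\Delta$ is the number of branches issuing from it. Points with $k\ge3$ are *junctions*.

Let $e_1,\dots,e_{2\gamma+2}$ be the points of odd valence, and put $w=\prod(z-e_j)^{1/2}\sim z^{\gamma+1}$. Then $w$ is holomorphic in $\mathbb C\setminus\Delta$ and $w^+=-w^-$. It is known [Y, §1] that $2\partial g=A/w$ for a polynomial $A$, and that $(A/w)^2$ has order $k-2$ at a point of valence $k$. Integration gives a conformal coordinate $u$, centred at that point, in which
$$g=|\operatorname{Im}u^{k/2}|,\qquad \Delta=\{u^k\ge0\}.\tag{1}$$

### Previous results

Nuttall [N] conjectured strong asymptotics for Cauchy integrals of $h\,dt/w^+$ on any S-contour, with $h$ Hölder continuous and zero-free. The best results I know are these.

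- Suetin [Su] treated disjoint arcs with Hölder $h$.
- Baratchart and Yattselev [BY] treated three arcs meeting at a point, with Dini-continuous $h$.
- Yattselev [Y] treated every S-contour with analytic $h$. The Hölder case is announced there, but I know of no published proof.
- Aptekarev and Yattselev [AY1] treated analytic Jacobi-type weights whose junctions are all of type (II) below.
- Barhoumi and Yattselev [BaY] treated piecewise analytic weights on a cross and on a trefoil. They allow some junction singularities that Theorem 1 does not cover.

On a segment, Magnus [M] proved convergence of $\pi_n$ for positive weights multiplied by continuous zero-free functions.

For algebraic $f$, Stahl conjectured that the number of spurious poles is bounded. Gonchar and the Chudnovskys conjectured that the partial quotients of $f$ have bounded degree, which is the functional Roth theorem [U] with $\varepsilon=0$. Both conjectures were known for functions in general position; see [AY2].

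### A Szegő theorem

Let $d\nu=h\,dt/w^++d\nu_s$ be a finite complex measure on $\Delta$, with $\nu_s$ singular. Call $\nu$ *admissible* if the following hold.

**(A1)** $\int_\Delta\log|h|\,|dt/w^+|>-\infty$.

**(A2)** Near each point that is not a junction, $d\nu/d|\nu|$ takes its values in a sector of opening less than $\pi$.

**(A3)** Near each junction $\nu_s=0$, and one of the following holds.

- (I) The function $h$ has a finite nonzero limit at the junction.
- (II) The valence is 3, and the densities $d\nu/dt$ on the three outward-oriented arcs have finite nonzero limits with sum zero.

Let $\mathfrak R$ be the Riemann surface of $w$; it has genus $\gamma$. We write $\mathbf z$ for a point over $z$. The sheets $D_1,D_2$ over $D$ are those where $w(\mathbf z)=w(z)$ and $w(\mathbf z)=-w(z)$. Their common boundary $L$ is oriented with $D_1$ on the left, which is the $+$ side. Put $\mathfrak R_0=\mathfrak R\setminus\{\infty_1,\infty_2\}$, and let $G=g$ on $D_1$ and $G=-g$ on $D_2$. Define
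$$\mathcal C\mu(\mathbf z)=\frac{w(\mathbf z)}{2\pi i}\int_\Delta\frac{d\mu(t)}{t-z},\qquad S=\exp\big(-\mathcal C(\log h\,dt/w^+)\big),$$
with the branch of $\log h$ fixed in §2. Then $S^-=hS^+$ a.e. on $L$.

Consider the functions $\Psi=SB$, with $B$ holomorphic on $\mathfrak R_0$, that satisfy
$$\Psi=O(z^n)\ \text{at }\infty_1,\qquad \Psi=O(z^{\gamma-n})\ \text{at }\infty_2.\tag{2}$$
They are the sections of a line bundle of degree $\gamma$, so Riemann–Roch provides a nonzero one, $\Psi_n$. Its zero divisor $\mathcal D_n$ has degree $\gamma$. Normalize it by $\max|\Psi_n|e^{-nG}=1$ on the preimage of a fixed circle surrounding $\Delta$.

Write $\Psi_n(z)$ and $\Psi_n^*(z)$ for its values on $D_1$ and $D_2$. In the setting of [BY], $\Psi_n$ is a multiple of their $S_n$. Call a divisor *special* if it contains a full fibre of $\mathfrak R\to\overline{\mathbb C}$.

**Theorem 1.** *Let $\nu$ be admissible on an arbitrary S-contour, let $f(z)=\frac1{2\pi i}\int\frac{d\nu(t)}{t-z}$, and normalize $\int|q_n|^2d|\nu|=1$. Every infinite set of indices contains a sequence along which $\mathcal D_n$ converges to a divisor $\mathcal D$ and the following hold. There is a rational function $r(z)\not\equiv0$, constant unless $\mathcal D$ is special, such that $\mathcal D'=\mathcal D+\operatorname{div}_{\mathfrak R}r\ge0$ and:*

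1. *$q_n/\Psi_n\to r$ and $wR_n/\Psi_n^*\to r$ locally uniformly in $D$, off the projection of $\mathcal D$.*
2. *The zeros of $q_n$ in $D$, with $n-\deg q_n$ of them placed at $\infty$, converge to the part of $\mathcal D'$ on $D_1$.*
3. *Locally uniformly on $D$ minus at most $\gamma$ points,*
$$f-\pi_n=(1+o(1))\frac{\Psi_n^*}{w\Psi_n}.$$

Thus for all large $n$ we have $\deg q_n\ge n-\gamma$, and a given compact subset of $D$ contains at most $\gamma$ poles of $\pi_n$. If $\gamma\le1$, as in [BY], then $\mathcal D$ is never special. Hence $q_n=c_n\Psi_n+o(e^{ng})$ along the full sequence, with $|c_n|\asymp1$.

**The hypotheses cannot be dropped.**

- Condition (A1) is already necessary in Szegő's theorem for positive measures on a segment.
- Opening $\pi$ cannot be allowed in (A2). On $[-1,1]$ take $h(t)=t$. For odd $n$, the $n$th Chebyshev polynomial divided by $z$ is a valid $q_n$, and its degree is $n-1<n-\gamma$.
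- Continuity on each closed arc cannot replace (A3). On $\{z^3\in[0,1]\}$, where $\gamma=1$, take $f(z)=\int_0^1x^{-1/6}(1-x)^{-1/2}(x-z^3)^{-1}dx$. Then $h$ is a nonzero constant on each arc, but $q_{3j+2}$ can be taken of degree $3j$.

The error bound of [BY] also extends to every S-contour, without the Dini condition. Let $\|Y\|$ be the sum of the norms of the traces $Y^\pm$ in $L^2(L,|dz/w|)$.

**Theorem 2.** *Let $\nu_s=0$ and let $h$ be continuous and zero-free. Let $P_n$ be a best uniform approximation of degree at most $n$ to $1/h$ on $\Delta$, with error $\omega_n$. Put $\widehat Y_n=q_n-P_nwR_n$ on $D_1$ and $\widehat Y_n=wR_n$ on $D_2$. Along any sequence for which $\mathcal D_n$ has no special limit point, and for large $n$,*
$$\|\widehat Y_n-c_n\Psi_n\|\le C\omega_n,\qquad |c_n|\asymp1 .$$

### All algebraic functions

Let $f$ be an irrational algebraic germ, holomorphic at $\infty$, and let $D$ be its Stahl domain (see §5). Choose a nonzero polynomial $a$ such that $af$ is a root of a monic irreducible polynomial over $\mathbb C[z]$. Let $E$ be the set of distinct zeros of the discriminant of that polynomial, and put
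$$N=\#E+\deg a-2.$$
Take $p_n,q_n$ coprime, and define the integer $\epsilon_n\ge0$ by $|q_nR_n|\asymp|z|^{-1-\epsilon_n}$ at $\infty$.

**Theorem 3.** *For every compact $K\subset D$ and all large $n$,*
$$\epsilon_n+\#\{\text{zeros of }a\,q_nR_n\text{ in }K\cap\mathbb C\}\le N,$$
*counting multiplicity. In particular, $\pi_n$ has at most $N$ poles in $K$.*

The numbers $\epsilon_n+1$ are the degrees of the partial quotients of $f$. So Theorem 3 proves both conjectures above. In particular, all but finitely many reduced fractions $p/q$ satisfy
$$\operatorname{ord}_\infty(f-p/q)\le2\deg q+N+1 .$$
The bound is attained. For $f=(z^k-1)^{1/k}-z$ we have $N=k-2$. Since $f/z$ is a series in $z^{-k}$, we also have $\epsilon_{kj}\ge k-2$ for all $j$.

**Sources of ideas.** The boundary problem on $\mathfrak R$ goes back to Nuttall and Suetin, and $\widehat Y_n$ comes from [BY]. Lemma 4 follows Faber and Widom [W]. Reflection in an S-arc underlies Stahl's method, and Airy models are standard at trivalent points [AY1]. Section 5 extends Kolchin's Wronskian argument [K]. It is influenced by the tangency counts of Ulmer and Urzúa [UU] and by Yamanoi's use of holomorphic motions [Ya].

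## 2. Preliminaries

We use standard facts about the Hardy and Smirnov classes $H^p,E^p,N^+$ [G]. We also use that the Cauchy singular operator on a finite union of rays from $0$ is bounded in $L^2(|u|^\alpha|du|)$ for $|\alpha|<1$ [BK]. Constants never depend on $n$.

**Local form of $\mathcal C$.** Near a point of $L$, use the coordinate $\zeta=\sqrt u$ for odd $k$ and $\zeta=\pm u$ for even $k$. Then $L$ is a union of lines through $0$. For $k\le2$ we arrange that $L=\mathbb R$, with $D_1$ above it.

The kernel $(w(\mathbf t)+w(\mathbf z))/(2(t-z))$ is holomorphic on $\mathfrak R_0^2$ off the diagonal. Its polar part is $(w\,d\zeta/dz)(\mathbf t)/(\zeta(\mathbf t)-\zeta(\mathbf z))$, and its sum over the two points above $t$ is $w(\mathbf z)/(t-z)$. Hence, locally,
$$\mathcal C\mu=\mathsf C\tilde\mu+\text{a holomorphic function}.\tag{3}$$
Here $\mathsf C$ is the ordinary Cauchy integral, and $\tilde\mu$ is the lift of $\mu$ multiplied by the zero-free holomorphic function $w\,d\zeta/dz$. If $d\mu=\phi\,dt/w^+$, then $d\tilde\mu=\phi\,d\zeta$.

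**The branch of $\log h$.** Cut $\Delta$ at its junctions of type (II). The result is a forest on which $h/|h|$ lies locally in sectors of opening less than $\pi$. A partition of unity gives a continuous function $b$ with $\operatorname{Re}(\bar bh)\ge c|h|$ a.e., where $c>0$. This $b$ has no zeros, so it has a continuous argument on the forest. Put
$$\theta=\arg b+\operatorname{Arg}(\bar bh),\qquad \log h=\log|h|+i\theta.$$
Near any point other than a junction, $\theta$ differs from a constant by a function of essential supremum less than $\pi/2$. It has a limit at junctions of type (I), and a limit along each arc at junctions of type (II).

**Lemma 4.** *There are zero-free holomorphic functions $T_n$ on $\mathfrak R_0$ such that $\log|T_n|-nG$ is locally bounded, uniformly in $n$. There are also polynomials $t_n$ of degree $n$ with $t_n=T_n|_{D_1}+O(1)$ on bounded sets.*

*Proof.* The differential $A\,dz/w$ has imaginary periods, and residues $\mp1$ at the infinities. Choose differentials $\eta_1,\dots,\eta_{2\gamma}$ of the second kind, with poles only at $\infty_2$, dual to a homology basis. Choose $c_{nj}\in i[0,2\pi)$ so that
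$$T_n=\exp\int\Big(nA\,dz/w+\sum_jc_{nj}\eta_j\Big)$$
is single-valued, the integral starting on $L$. This proves the first claim.

The function $T_n$ has a pole of order $n$ at $\infty_1$. Let $t_n$ be its polynomial part there. The sum $T_n|_{D_1}+T_n|_{D_2}$ is entire, so for large fixed $\varrho$ and $|z|<\varrho$,
$$t_n(z)=T_n|_{D_1}(z)+T_n|_{D_2}(z)-\frac1{2\pi i}\oint_{|t|=\varrho}\frac{T_n|_{D_2}(t)}{t-z}\,dt .$$
The last two terms are $O(1)$ for $|z|\le\varrho/2$. ∎

**Lemma 5.** *After passing to a subsequence, $\mathcal D_n\to\mathcal D$ and $\Psi_n/T_n\to F_0\not\equiv0$ locally uniformly on $\mathfrak R_0\setminus L$.*

*Suppose also that functions $Y_n$, holomorphic on $\mathfrak R_0\setminus L$, satisfy (2), that $Y_n/T_n\to F\not\equiv0$ locally uniformly, and that $F/S$ extends holomorphically to $\mathfrak R_0$. Then $F=rF_0$, where $r$ is rational in $z$, $\mathcal D+\operatorname{div}r\ge0$, and $r$ is constant unless $\mathcal D$ is special. On $\mathfrak R\setminus L$, the zeros of $Y_n$, counted relative to (2), converge to $\mathcal D+\operatorname{div}r$, and $Y_n/\Psi_n\to r$ off $\mathcal D$.*

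*Proof.* Outside the normalizing circle choose a holomorphic $\Phi$ with $|\Phi|=e^g$. Put $\tau_n=\Phi^n$ on $D_1$ and $\tau_n=z^\gamma\Phi^{-n}$ on $D_2$. The functions $(T_n/\tau_n)^{\pm1}$ are locally uniformly bounded, so we may assume that they converge.

Apply the maximum principle to $\Psi_n/(ST_n)$ inside the circle and to $\Psi_n/\tau_n$ outside it. The theorems of Montel and Hurwitz give the first claim.

In the same way, $Y_n/\tau_n$ converges near both infinities. So $r=F/F_0$ is meromorphic on $\mathfrak R$, with $\mathcal D+\operatorname{div}r\ge0$. In particular its degree is at most $\gamma$.

Compose $r$ with a Möbius map so that it is finite at the branch points. Let $*$ be the sheet involution. Then $r(\mathbf z)-r(\mathbf z^*)$ has at most $2\gamma$ poles and at least $2\gamma+2$ zeros, so it vanishes. Thus $r$ is a function of $z$. If it is not constant, its polar divisor contains a full fibre, and so does $\mathcal D$. The last assertions follow from Hurwitz's theorem. ∎

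## 3. Proof of Theorem 1

The polynomial $q_n$ is $\nu$-orthogonal to all polynomials of degree less than $n$. Therefore
$$P(z)R_n(z)=\frac1{2\pi i}\int\frac{P(t)q_n(t)\,d\nu(t)}{t-z}\qquad(\deg P\le n).\tag{4}$$
Put $Y_n=q_n$ on $D_1$ and $Y_n=w(z)R_n$ on $D_2$. This function satisfies (2). Put also
$$X_n=\mathcal C(q_n\nu)=w(\mathbf z)R_n(z),\qquad M_n=|q_n|e^{-ng}+|R_n|e^{ng}.$$
We verify the hypotheses of Lemma 5.

### Step 1. Bounds

Apply (4) with $P=1$ and with $P=t_n$. By Lemma 4, on bounded sets,
$$|R_n|e^{ng}\le C/\operatorname{dist}(z,\Delta).\tag{5}$$

Let $\omega_z$ be harmonic measure for $D$, so that $d\omega_\infty=|A/w|\,|dt|/\pi$. Put $h_1=\min(1,|h|)$ and
$$U(z)=-\int\log h_1\,d\omega_z,\qquad H_n(z)=\int|q_n|^2h_1\,d\omega_z .$$
The function $U$ is finite by (A1), and $H_n(\infty)\le C$. Subharmonicity of $\log|q_n|-ng$ and Jensen's inequality give
$$|q_n|^2e^{-2ng}e^{-U}\le H_n.\tag{6}$$
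So $M_n$ is locally uniformly bounded in $\mathbb C\setminus\Delta$. Pass to a subsequence along which $Y_n/T_n\to F$ on $\mathfrak R_0\setminus L$.

Fix a point of $\Delta$, with coordinate (1). The circles $|u|=s$ cross $\Delta$ orthogonally. By Fatou's theorem, $U$ is bounded on such a circle for almost every small $s$. We use only these radii. Harnack's inequality gives $H_n\le C/\operatorname{dist}(z,\Delta)$ on the circle. Hence $M_n\le C_s/\operatorname{dist}(z,\Delta)$ there. Put
$$m=\big(1-(u/s)^k\big)^2,\qquad \beta_n=\oint_{|u|=s}\frac{|m|\,M_n}{\operatorname{dist}(z,\Delta)}\,|du| .$$
On the circle $|m|\le C_s\operatorname{dist}(z,\Delta)^2$. So $\beta_n$ is bounded, and $\beta_n\to0$ if $F\equiv0$.

Now let $Z$ be of class $E^2$ in each sector of a slightly larger disc, in the $u$- or $\zeta$-plane. Suppose that $|Z|\le CM_n$ on the circle. Cauchy's formula gives
$$mZ=\mathsf C\big(m(Z^+-Z^-)\big)+O(\beta_n).\tag{7}$$
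The integral is taken over the rays inside the disc. The error is the integral over the circle, and its bound is uniform on the rays and on $|u|\le s/2$.

### Step 2. The limit is not zero

Suppose $F\equiv0$. We show that every point of $\Delta$ has a neighbourhood on which $\int|q_n|^2d|\nu|\to0$. By compactness, this contradicts the normalization.

**Valence 1 or 2.** Let $z^\#$ be the point with coordinate $\bar u$, and put $q_n^\#(z)=\overline{q_n(z^\#)}$. This function is holomorphic and equals $\bar q_n$ on $\Delta$. By (4) and Fubini's theorem,
$$\int_{\Delta\cap\{|u|<s\}}m|q_n|^2d\nu=-\oint_{|u|=s}m\,q_n^\#R_n\,dz .$$
By (1), $g(z^\#)=g(z)$. So the integrand on the right is at most $|m(z)|M_n(z^\#)M_n(z)$ in modulus. This is bounded and tends to zero a.e., so the left side tends to zero. Since $m>0$ on $\Delta\cap\{|u|<s\}$, condition (A2) gives the claim.

**Type (I).** Let $h_0$ be the limit of $h$ at the junction. On the disc or discs above $|u|\le s$, put
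$$Z_n=(X_n-h_0q_n\mathbf 1_{D_1})/T_n .$$
By (3), its jump is $(h-h_0)q_n/T_n$. Since $X_n$ is odd under the involution,
$$hq_n=X_n^+-X_n^-=-X_n^-(\mathbf t^*)-X_n^-(\mathbf t)\quad\text{on }L.$$
Hence (7) gives, in $L^2(|d\zeta|)$,
$$\|mq_n\|_2\le C\|mZ_n^-\|_2\le C'\sup_{|u|<s}|h-h_0|\;\|mq_n\|_2+O(\beta_n).$$
The constant $C'$ is independent of $s$. For small $s$ the first term on the right is absorbed, and the claim follows.

**Type (II).** Let $\rho_j$ be the limit of $d\nu/dt$ on the ray $\arg u=2\pi j/3$, with $j$ taken modulo 3. Put $\kappa=(3n/2)^{2/3}$ and
$$y_j(u)=e^{-2\pi ij/3}\operatorname{Ai}\big(\kappa e^{-\pi i(2j+1)/3}u\big).$$
Then $\sum y_j=0$. Since also $\sum\rho_j=0$, the entire function
$$Q=\frac{\rho_{j+1}y_j-\rho_{j-1}y_{j-1}}{\rho_0\rho_1\rho_2}$$
does not depend on $j$. Put $V=y_j/\rho_{j-1}$ in the sector between rays $j$ and $j+1$. Then $V^+-V^-=\rho_jQ$ on ray $j$. Set
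$$(Q_1,V_1)=\kappa^{1/4}(Q,V),\qquad (Q_2,V_2)=\kappa^{-5/4}(Q',V'),\qquad \sigma=(|u|+\kappa^{-1})^{1/4}.$$
By the Airy Wronskian, $Q_1V_2-Q_2V_1$ is a nonzero constant independent of $n$. The standard Airy bounds give
$$|Q_1|e^{-ng}+|V_1|e^{ng}\le C\sigma^{-1},\qquad |Q_2|e^{-ng}+|V_2|e^{ng}\le C\sigma .$$

The functions $Z_i=q_nV_i-R_nQ_i$ have jumps $(\rho_j-d\nu/dt)q_nQ_i$, and they are $O(M_n)$ on the circle. Solving for $q_n$ and $R_n$ gives
$$M_n\le C\big(\sigma|Z_1|+\sigma^{-1}|Z_2|\big).\tag{8}$$
Since $\sigma^2\asymp|u|^{1/2}+\kappa^{-1/2}$, the Cauchy operator is bounded in $L^2(\sigma^2|du|)$ uniformly in $n$. By duality the same holds in $L^2(\sigma^{-2}|du|)$. So (7) and (8) give, in $L^2(|du|)$,
$$\|mq_n\|_2\le\varepsilon(s)\|mq_n\|_2+O(\beta_n),$$
where $\varepsilon(s)\to0$ as $s\to0$. The claim follows. Thus $F\not\equiv0$.

### Step 3. Continuation of $F/S$ across $L$, away from junctions

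Work in a small $\zeta$-disc in which $L=\mathbb R$. Along a further subsequence, $q_n/T_n$ converges weakly in $L^2(|\tilde\nu|)$ to some $\phi$.

By (3), the function $X_n/T_n-\mathsf C(q_n\tilde\nu/T_n)$ is holomorphic in the disc. By (5) it is $O(|\operatorname{Im}\zeta|^{-2})$. The cube root of its modulus is subharmonic and has bounded integral, so these functions form a normal family.

Above the axis, $X_n/T_n\to0$ by (5). Below the axis, $X_n/T_n\to-F$. Thus the function equal to $0$ above and to $-F$ below is $\mathsf C(\phi\tilde\nu)$ plus a holomorphic function. Cauchy integrals of measures are in $N^+$, and their jump is a.e. the density of the absolutely continuous part. So $F$ is locally in $N^+$ below the axis, and $F^-=h\phi$ a.e.

Above the axis, choose a holomorphic $O$ with $|O|^2=e^{-U}$. It is outer, and $|O|^2=h_1\le|h|$ a.e. on the axis. By (6), the functions $q_nO/T_n$ are bounded in $H^2$ of the upper half-disc. Hence $FO\in H^2$, and their boundary values converge weakly in $L^2_{\rm loc}$ to $F^+O$. They also converge weakly to $\phi O$. So $F\in N^+$ there and $F^+=\phi$.

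By (3), $S^{\pm1}$ is locally in $N^+$ on both sides, and
$$|S^+|^{-1}\le C|h|^{1/2}e^{|\tilde\theta|/2},$$
where $\tilde\theta$ is the local Hilbert transform of $\theta$. Since $\|\theta-\text{const}\|_\infty<\pi/2$ locally, Zygmund's theorem gives $e^{|\tilde\theta|}\in L^1_{\rm loc}$. Since $\phi|h|^{1/2}\in L^2$, we obtain
$$F^-/S^-=F^+/S^+\in L^1_{\rm loc}.$$
By Smirnov's theorem, $F/S$ is locally in $H^1$ on both sides. By Morera's theorem, it continues holomorphically across the axis.

### Step 4. Junctions are removable

Let $d=\operatorname{dist}(\zeta,L)$. If a bounded function on $L$ tends to zero at the origin, its Cauchy integral is at most $\varepsilon\log(1/d)+C_\varepsilon$ in modulus near the origin, for every $\varepsilon>0$.

At type (I), this gives $|1/S|\le Cd^{-\varepsilon}$. Formula (7) for $Z_n$, with the Cauchy–Schwarz inequality, gives $|F|\le Cd^{-1/2}$.

At type (II), $L$ consists of three consistently oriented lines. On each of them $\log h=\log|\zeta|+\text{const}+o(1)$. The local Cauchy integral of $\log|\zeta|$ over one line is $\pm\frac12\log|\zeta|+O(1)$, with the plus sign on its left. Each sector of $D_1$ lies to the left of two lines, and each sector of $D_2$ to the left of one. Hence
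$$|1/S|\le C|\zeta|^{\pm1/2}d^{-\varepsilon},$$
with the upper sign on $D_1$.

Now combine (7), (8), Cauchy–Schwarz and the estimate
$$\int|t|^{\pm1/2}|t-u|^{-2}|dt|\le C|u|^{\pm1/2}/\operatorname{dist}(u,\Delta),$$
where the integral is over the rays. They give
$$\limsup M_n\le C\operatorname{dist}(u,\Delta)^{-1/2}\le C(|\zeta|d)^{-1/2}.$$
Since $|w|\asymp|\zeta|$, we get $|F|\le C|\zeta|^{\mp1/2}d^{-1/2}$.

In both cases $F/S$ is holomorphic in a punctured disc, by Step 3, and is $O(d^{-2/3})$. Averaging over the disc of radius $|\zeta|/2$ about $\zeta$ gives $F/S=O(|\zeta|^{-2/3})$. So the singularity is removable.

Lemma 5 now gives assertions 1 and 2. If $r$ has degree $l$ in $z$, then $\mathcal D$ contains $l$ full fibres. So $\mathcal D$ projects onto at most $\gamma-l$ points. Off these points and the at most $l$ zeros of $r$, we may divide the two limits in assertion 1. This gives assertion 3. ∎

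## 4. Proof of Theorem 2

Let $\mathcal H_n$ be the space of holomorphic functions on $\mathfrak R_0\setminus L$ that satisfy (2) and are of class $E^2$ in every local sector along $L$.

Locally, $\log h$ is a constant plus an arbitrarily small bounded function. Zygmund's theorem on each line of $L$, with Hölder's inequality, shows that $S^{\pm1}$ is locally in $E^2$. So $\Psi_n\in\mathcal H_n$. We claim that for large $n$ in the given sequence,
$$\inf_c\|Y-c\Psi_n\|\le C\|Y^--hY^+\|_2\qquad(Y\in\mathcal H_n).\tag{9}$$

Suppose not. Pass to a subsequence as in Lemma 5, and pick $\mathbf z_0\in\mathfrak R_0\setminus L$ with $F_0(\mathbf z_0)\neq0$. After subtracting multiples of $\Psi_n$ and rescaling, we get $Y_n\in\mathcal H_n$ with
$$\|Y_n\|=1,\qquad Y_n(\mathbf z_0)=0,\qquad \|Y_n^--hY_n^+\|_2\to0 .$$
The subharmonic functions $|Y_n|^2e^{-2ng}$ on $D_1$ and $|Y_n|^2e^{2(n-\gamma)g}$ on $D_2$ are majorized by the harmonic extensions of their boundary values. So Step 1 applies, with $|Y_n/T_n|$ in place of $M_n$. We may assume that $Y_n/T_n\to F$.

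By Cauchy's formula as in (7), $F$ is locally in $E^2$ and the traces converge weakly. Hence $F^-=hF^+$. Then $F/S$ is locally in $E^1$ and has no jump, so it is holomorphic on $\mathfrak R_0$. By Lemma 5, $F$ is a constant multiple of $F_0$. Since $F(\mathbf z_0)=0$, we have $F\equiv0$.

Fix a point of $L$, and let $h_0$ be the value of $h$ there. Apply (7) to the function equal to $h_0Y_n/T_n$ on $D_1$ and to $Y_n/T_n$ on $D_2$. Its jump is $(h_0-h)Y_n^+/T_n+o(1)$ in $L^2$. Absorbing the first term as in Step 2, we find that $Y_n^\pm\to0$ in $L^2$ near the point. This contradicts $\|Y_n\|=1$ and proves (9).

By (3), $\widehat Y_n\in\mathcal H_n$ and $\|\widehat Y_n\|\le C$. The relation $(wR_n)^++(wR_n)^-=hq_n$ gives
$$(\widehat Y_n^--h\widehat Y_n^+)(\mathbf t)=(hP_n-1)\,\widehat Y_n^-(\mathbf t^*).$$
The right side has norm $O(\omega_n)$, so (9) gives the estimate. Finally, $\omega_n\to0$ by Mergelyan's theorem. Comparison with Theorem 1 on $D_2$ then gives $|c_n|\asymp1$. ∎

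## 5. Proof of Theorem 3

We use two published theorems.

**Stahl's theorem** [St]. *There is an S-contour $\Delta$ such that $f$ continues meromorphically to $D=\overline{\mathbb C}\setminus\Delta$, with $f^+\not\equiv f^-$ on each arc. The zero counting measures of $q_n$, divided by $n$, converge weakly to the equilibrium measure of $\Delta$. Moreover $\frac1n\log|f-\pi_n|\to-2g$ in capacity on compact subsets of $\mathbb C\setminus\Delta$.*

On the existence of $\Delta$, see also [AY1] and [Ko].

**Tolsa's theorem** [T]. *Analytic capacity is semiadditive. On a compact set it is comparable to the supremum of the masses of positive measures on that set whose Cauchy transforms are bounded by 1.*

The plan is to bound from below the winding number of $q_n'R_n-q_nR_n'$ around $\Delta$. We interpret it as a count of tangencies between the graph of $\pi_n$ and local foliations that contain the graphs of all branches of $f$.

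Replace $f,p_n,R_n$ by $af,ap_n,aR_n$, and write $p,q,R$ without the index. The branches $f_j$ of $f$ are now locally bounded in $\mathbb C$. They are holomorphic and take distinct values off $E$. We write $\operatorname{wind}(\phi,\Gamma)$ for the increment of $\arg\phi/2\pi$ along $\Gamma$.

### Local foliations

**Lemma 6.** *Each $e\in\mathbb C$ is the centre of a disc $U$, with $U\cap E\subset\{e\}$, for which there is a smooth function $v(z,x)$ on $(U\setminus E)\times\mathbb C$ and a constant $x_0$ such that*
$$v(z,f_j(z))=f_j'(z)\ \text{ for all }j,\qquad v=0\ \text{ for }|x|\ge x_0,\qquad v_{\bar z}+\bar v\,v_{\bar x}=0 .$$

*Proof.* We prove the following statement. Given finitely many distinct holomorphic germs at $t=0$, there is a smooth foliation of $\{0<|t|<\delta\}\times\mathbb C$ with three properties:

- its leaves are locally graphs of holomorphic functions of $t$;
- the graphs of the given germs are leaves;
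- it is horizontal for $|x|$ larger than a fixed constant.

We use induction on the largest order of vanishing of a difference of two germs. Let $c$ run through the values of the germs at $0$. Choose $\eta$ so that the discs $|x-c|\le2\eta$ are disjoint. Outside the discs $|x-c|\le\eta$, take horizontal leaves.

Suppose only one germ $\phi$ has $\phi(0)=c$. Take the leaves
$$x=\xi+\chi(|\xi-c|)\,(\phi(t)-c),$$
where $\chi$ is smooth, equals 1 near $0$ and vanishes beyond $\eta/2$. For small $t$ the map $\xi\mapsto x$ is a diffeomorphism. This foliation is smooth at $t=0$ as well.

Suppose several germs have the value $c$. Apply the induction hypothesis to the germs $(\phi-c)/t$, in the variable $y=(x-c)/t$. Choose $y_0$ so that these graphs lie in $|y|<y_0/2$ and the foliation is horizontal for $|y|\ge y_0/2$. Use that foliation for $|y|\le y_0$. Fill the remaining region $y_0|t|\le|x-c|\le\eta$ with the leaves
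$$x=c+\exp\big(\alpha(s)+\beta(s)\log t+i\vartheta\big),\qquad 0\le s\le1,\quad\vartheta\in\mathbb R .$$
Here $\alpha,\beta$ are smooth real functions such that:

- $(\alpha,\beta)=(\log y_0+s,\,1)$ on $[0,\frac13]$;
- $(\alpha,\beta)=(\log\eta+s-1,\,0)$ on $[\frac23,1]$;
- $\beta'<0$ on $(\frac13,\frac23)$.

For small $|t|$ we have $\alpha'+\beta'\log|t|>0$ on $[0,1]$. So $s$ is a smooth function of $(t,x)$, and these leaves form a foliation with the single-valued slope $\beta(s)(x-c)/t$. It agrees with the neighbouring foliations near both boundaries. This completes the induction.

If the union of the graphs is invariant under a finite group of rotations $(t,x)\mapsto(\omega t,\omega^lx)$, the foliation can be made invariant too. Perform the construction for one $c$ in each orbit and transport it. The explicit pieces are invariant under the stabilizer of $c$. That stabilizer acts on $(t,y)$ by rotations of the same kind, so the induction applies.

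If $e\notin E$, take $t=z-e$; only the first case occurs. If $e\in E$, take $z-e=t^k$ with $k\ge2$ such that all the $f_j$ are holomorphic in $t$. Use the group $(t,x)\mapsto(\omega t,x)$ with $\omega^k=1$. The foliation descends to the $z$-disc.

Let $v$ be its slope $dx/dz$. Applying $\bar\partial$ to the identity $v(z,x(z))=x'(z)$ along a leaf gives the last equation of the lemma. ∎

For holomorphic $p$ and $q\not\equiv0$, put
$$W_v=p'q-pq'-q^2v(z,p/q).$$
This function is continuous on $U\setminus E$.

**Lemma 7.** *Let $O\Subset U$ be open with smooth boundary. Suppose that $\partial O$ misses $E$ and that $W_v\ne0$ on $\partial O$. Then $\operatorname{wind}(W_v,\partial O)\ge-\#(E\cap O)$.*

*Proof.* Put $x=p/q$. Near a pole of $x$, the function $W_v$ is holomorphic. Elsewhere $W_v=q^2s$ with $s=x'-v(z,x)$, and Lemma 6 gives $\bar\partial s=-v_{\bar x}\,\bar s$. By the Carleman similarity principle, $s$ is locally a holomorphic function times a continuous zero-free one. So the zeros of $W_v$ are isolated and have positive index. This settles the case $E\cap O=\emptyset$.

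Now let $e\in E\cap O$, and pass to the variable $t$, where $z-e=t^k$. The corresponding expression in $t$ is $kt^{k-1}W_v$. Replacing $(p,q)$ by $(tp,tq)$ multiplies it by $t^2$.

Replace this pair in turn by $(tp+\varepsilon,tq)$, with small $\varepsilon\ne0$. The boundary winding number does not change. The new quotient has a pole at $t=0$, so the new expression is holomorphic there. All its zeros therefore have positive index, and
$$k\operatorname{wind}(W_v,\partial O)+(k-1)+2\ge0.$$
Since $k\ge2$ and the winding number is an integer, it is at least $-1$. ∎

### Where a logarithmic derivative is small

Call a sequence of compact sets *thin* if the supremum of the diameters of their components tends to zero.

Thinness is a local property, and finitely many fixed points may be ignored when checking it. Indeed, a continuum of diameter at least $\varepsilon$ contains a point at a definite distance from those points. The component of that point in a small closed disc about it reaches the boundary of the disc.

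**Lemma 8.** *Let $F_1,F_2$, depending on $n$, be holomorphic in a fixed neighbourhood of a closed disc. Suppose that $\frac1n\log|F_i|\to H_i$ in $L^1_{\rm loc}$ there, where the $H_i$ are harmonic and $\lambda=2\partial(H_1-H_2)$ has no zeros. Then the following subsets of the disc form a thin sequence:*
$$\{F_1F_2=0\}\ \cup\ \Big\{\operatorname{Re}\frac{F_1'/F_1-F_2'/F_2}{n\lambda}\le\frac12\Big\}.$$

*Proof.* The limits are harmonic, so the $F_i$ have $o(n)$ zeros in a slightly larger disc. Use the Riesz decomposition there, together with the boundedness of $(1/\lambda(z)-1/\lambda(t))/(z-t)$. This gives, uniformly on the disc,
$$\frac{F_1'/F_1-F_2'/F_2}{n\lambda}=1+o(1)+\int\frac{d\mu_n(t)}{z-t}.$$
Here $\mu_n$ is a complex measure on those zeros, and $\|\mu_n\|\to0$.

Let $J$ be a continuum in our set. Its analytic capacity is at least $\frac14\operatorname{diam}J$. Remove sufficiently small open discs about the zeros. By Tolsa's theorem, what remains of $J$ carries a positive measure $\sigma$ of mass at least $c\operatorname{diam}J$, whose Cauchy transform is bounded by 1 off its support.

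For large $n$, the real part of the integral above is at most $-\frac14$ on that support. Hence
$$\tfrac14\|\sigma\|\le\Big|\iint\frac{d\sigma(z)\,d\mu_n(t)}{z-t}\Big|\le\|\mu_n\| .$$
So $\operatorname{diam}J\le4\|\mu_n\|/c\to0$. ∎

### The count

Scale $q$ so that $\frac1n\log|q|\to g$ in $L^1_{\rm loc}(\mathbb C)$, as Stahl's theorem allows. Cauchy's formula on a large circle shows that $p$ is locally $O(e^{Cn})$. The same then holds for every $qf_j-p$.

Subharmonic functions that are locally uniformly bounded above and converge in measure also converge in $L^1_{\rm loc}$. So Stahl's theorem lets us apply Lemma 8 in two situations.

- Near a point of $\mathbb C\setminus\Delta$ where $\partial g\neq0$, take $(F_1,F_2)=(q,R)$. The limits are $g$ and $-g$.
- Near a point of valence 2 outside $E$, let $f_\pm$ be the branches continued from the two sides, and put $R_\pm=qf_\pm-p$. Take $(F_1,F_2)=(R_-,R_+)$. The limits are $\psi$ and $-\psi$, where $\psi=\pm g$ on the $\pm$ side. By (1), $\psi$ is harmonic and $\partial\psi\ne0$.

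Choose $\delta$ so small that $\Omega=\{g\le2\delta\}$ misses $K$, the set $E\setminus\Delta$, and the critical points of $g$ in $D$. Then $\{\delta\le g\le2\delta\}$ consists of $b\ge1$ annuli.

By Lemma 8, for large $n$ the exceptional set of $(q,R)$ does not join the two boundary curves of any of these annuli. So each annulus contains a smooth Jordan curve that separates its boundary curves and avoids that set. Let $\Gamma$ be the union of these curves, oriented counterclockwise. With $W_0=q'R-qR'$, we have
$$qR\neq0\quad\text{and}\quad\operatorname{Re}\frac{W_0}{4n\,\partial g\cdot qR}>\frac12\qquad\text{on }\Gamma.\tag{10}$$
On a level curve of $g$ the form $\partial g\,dz$ is imaginary, so $\operatorname{wind}(\partial g,\Gamma)=-b$. Let $z_n$ be the number of finite zeros of $qR$ outside $\Gamma$. The argument principle gives
$$\operatorname{wind}(W_0,\Gamma)=\deg a-1-\epsilon_n-z_n-b .\tag{11}$$
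It remains to show that the left side is at least $-\#E$.

**Gluing the foliations.** Cover $\Omega$ by finitely many discs $U_i$, each obtained by halving the radius of a disc from Lemma 6. Let $v_i$ be the corresponding slopes. With a subordinate partition of unity $\chi_i$, put
$$v=\sum\chi_iv_i,\qquad W=W_v,\qquad W_i=W_{v_i}.$$
About each point of $E\cap\Omega$ choose a small closed disc in $\{g<\delta\}$ that lies in one $U_i$ and misses the others. Let $\Omega'$ be $\Omega$ with the interiors of these discs removed. None of these choices depends on $n$.

Over $\Omega'$, the functions $v_i$ and $v$ are uniformly Lipschitz in $x$, and they equal $f_j'$ at $x=f_j$. Hence
$$|W_i-W|\le C_0M\quad\text{on }\Omega'\cap U_i,\qquad\text{where } M=|q|\min_j|qf_j-p|.\tag{12}$$
Put $\mathcal Z_n=\{z\in\Omega':|W|\le2C_0M\}$.

**The sequence $\mathcal Z_n$ is thin.** Off $\Delta$ we have $M\le|qR|$ and
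$$W=W_0+q^2(f'-v)=W_0+O(|qR|).\tag{13}$$

Near a point of valence 2 in $\Omega'$, put $\rho=f_+-f_-\neq0$. Since $R_+-R_-=\rho q$,
$$M\le|q|\min(|R_+|,|R_-|)\le C|R_+R_-| .$$
Let $\ell(z,x)$ be the affine function of $x$ that equals $f_\pm'$ at $x=f_\pm$. Direct computation gives
$$R_-'R_+-R_-R_+'=-\rho\,\big(p'q-pq'-q^2\ell(z,p/q)\big).$$
Also $|v-\ell|\le C\min_\pm|x-f_\pm|$. Therefore
$$W=-\rho^{-1}(R_-'R_+-R_-R_+')+O(|R_+R_-|).$$

In both situations, $|F_1'F_2-F_1F_2'|\le C|F_1F_2|$ on $\mathcal Z_n$. So for large $n$, the set $\mathcal Z_n$ lies locally in the set of Lemma 8. The two situations cover all but finitely many points of $\Omega'$. This proves thinness.

**Conclusion.** By (10) and (13), for large $n$ the curve $\Gamma$ misses $\mathcal Z_n$, and $\operatorname{wind}(W,\Gamma)=\operatorname{wind}(W_0,\Gamma)$.

Let $\mathcal Z$ be the compact set consisting of the small closed discs and the part of $\mathcal Z_n$ inside $\Gamma$. By thinness, each component of $\mathcal Z$ either has diameter $o(1)$ or lies within distance $o(1)$ of one small disc. So for large $n$ each component lies in a single $U_i$.

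In a compact metric space, each component is the intersection of its clopen neighbourhoods. Hence $\mathcal Z$ splits into finitely many disjoint compact pieces, each contained in some $U_i$. Enclose the pieces in smoothly bounded open sets $O_l\Subset U_{i(l)}$ whose closures are disjoint and lie inside $\Gamma$.

On the rest of the interior of $\Gamma$, the function $W$ is continuous and zero-free. On $\partial O_l$, inequality (12) gives $|W_{i(l)}/W-1|<\frac12$. By Lemma 7,
$$\operatorname{wind}(W,\Gamma)=\sum_l\operatorname{wind}(W,\partial O_l)=\sum_l\operatorname{wind}(W_{i(l)},\partial O_l)\ge-\#E .$$
Together with (11), this yields
$$\epsilon_n+z_n\le\#E+\deg a-1-b\le N .$$
Since $K$ lies outside $\Gamma$, Theorem 3 follows. ∎

## References

- [AY1] A. I. Aptekarev, M. L. Yattselev, Padé approximants for functions with branch points — strong asymptotics of Nuttall–Stahl polynomials, *Acta Math.* 215 (2015), 217–280.
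- [AY2] A. I. Aptekarev, M. L. Yattselev, The Gonchar–Chudnovskies conjecture and a functional analogue of the Thue–Siegel–Roth theorem, *Trans. Moscow Math. Soc.* 83 (2022), 251–268.
- [BY] L. Baratchart, M. L. Yattselev, Padé approximants to certain elliptic-type functions, arXiv:1205.4480.
- [BaY] A. Barhoumi, M. L. Yattselev, Asymptotics of polynomials orthogonal on a cross with a Jacobi-type weight, arXiv:1911.10533; Non-Hermitian orthogonal polynomials on a trefoil, arXiv:2303.17037.
- [BK] A. Böttcher, Yu. I. Karlovich, *Carleson Curves, Muckenhoupt Weights, and Toeplitz Operators*, Birkhäuser, 1997.
- [G] J. B. Garnett, *Bounded Analytic Functions*, Springer, 2007.
- [K] E. R. Kolchin, Rational approximation to solutions of algebraic differential equations, *Proc. Amer. Math. Soc.* 10 (1959).
- [Ko] A. V. Komlov, Existence of a "maximal" domain of meromorphy for an analytic function outside a polar compact set, arXiv:2608.26497.
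- [M] A. P. Magnus, Toeplitz matrix techniques and convergence of complex weight Padé approximants, *J. Comput. Appl. Math.* 19 (1987).
- [N] J. Nuttall, Asymptotics of diagonal Hermite–Padé polynomials, *J. Approx. Theory* 42 (1984).
- [St] H. Stahl, The convergence of Padé approximants to functions with branch points, *J. Approx. Theory* 91 (1997), 139–204.
- [Su] S. P. Suetin, Uniform convergence of Padé diagonal approximants for hyperelliptic functions, *Sb. Math.* 191 (2000).
- [T] X. Tolsa, Painlevé's problem and the semiadditivity of analytic capacity, *Acta Math.* 190 (2003), 105–149.
- [U] S. Uchiyama, Rational approximations to algebraic functions, *J. Fac. Sci. Hokkaido Univ.* 15 (1961).
- [UU] D. Ulmer, G. Urzúa, Bounding tangencies of sections on elliptic surfaces, *Int. Math. Res. Not.* (2021).
- [W] H. Widom, Extremal polynomials associated with a system of curves in the complex plane, *Adv. Math.* 3 (1969).
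- [Ya] K. Yamanoi, Zeros of higher derivatives of meromorphic functions in the complex plane, *Proc. London Math. Soc.* 106 (2013).
- [Y] M. L. Yattselev, Nuttall's theorem with analytic weights on algebraic S-contours, *J. Approx. Theory* 190 (2015); arXiv:1406.0832.
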